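\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\newcommand{\pf}[1][]{\medskip\noindent{\bf Proof#1:} }
\newcommand{\finthm}{\nopagebreak\hfill$\blacksquare$\medskip}
\newcommand{\finlem}{\nopagebreak\hfill$\square$\medskip}

\newtheorem{defi}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\sloppy
\title{On flat wedges and quasi-local mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We show that scalar curvature rigidity is not a local property of flat space. In every dimension $n\geq 3$, a flat wedge of angle $3\pi$ has compactly supported deformations of non-negative, somewhere positive scalar curvature. It follows that the scalar curvature of any metric can be increased on an immersed ball. We also obtain an embedded spacelike ball in Minkowski space whose initial data can be changed, away from the boundary, into non-vacuum data satisfying the dominant energy condition. Hence no quasi-local mass defined on all spheres can both vanish in Minkowski space and be positive in the presence of matter.
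\end{abstract}

\section{Introduction and generalities}

By the positive mass theorem of R. Schoen and S.-T. Yau \cite{SY}, a compactly supported perturbation of Euclidean space with non-negative scalar curvature is flat. R. Penrose \cite{Pe} asked for a quasi-local mass, that is, a mass of a bounded region which is read on its boundary. Two of the usual requirements are that it should vanish in Minkowski space and be positive for regions containing matter which obeys the dominant energy condition (see \cite{CY,Sz}). The known positivity theorems \cite{DM,ST,LY,WY} impose convexity conditions on the boundary. One may ask whether a better definition would make such conditions unnecessary. A positive answer would imply that no flat ball has a compactly supported deformation with non-negative, somewhere positive scalar curvature.

The following is known about such deformations. Scalar curvature can always be decreased locally, by work of J. Lohkamp \cite{Lo}. J. Corvino \cite{Co}, extending results of A. Fischer and J. Marsden \cite{FM}, showed that it can be increased on domains which are not static, and L.-H. Huang and D. Lee \cite{HL} treated initial data sets. Flat metrics are static, and for them the known results assert rigidity. It holds for domains embedded in $\R^n$ (see P. Miao \cite{Mi}), and for immersed domains with mean convex boundary, by F. Hang and X. Wang \cite{HW} and S. Raulot \cite{Ra}. Small geodesic balls of any static space are locally rigid \cite{QY}. S. Brendle, F. Marques and A. Neves \cite{BMN} found that the round hemisphere is not rigid, which disproved Min-Oo's conjecture. We shall see that the same phenomenon occurs in flat geometry as soon as the domain may overlap itself. Immersed flat balls were used earlier by M. Anderson and J. Jauregui \cite{AJ} to study the Bartnik mass.

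Paragraph \ref{rigid} lists the rigid cases. Paragraph \ref{stress} expresses the second variation of the total scalar curvature in terms of stress fields, and paragraph \ref{critical} finds an angle at which this quadratic form degenerates. The main theorem is stated in paragraph \ref{main}, where we prove its linear part. The metrics are constructed in paragraph \ref{construction}. Paragraph \ref{general} treats arbitrary metrics and initial data, and paragraph \ref{mass} answers the question on quasi-local mass in the negative.

\medskip
We begin with some definitions. The scalar curvature of a metric $g$ is denoted by $R(g)$.

\begin{defi} ---
A flat manifold without boundary $(X,\delta)$ is \emph{flexible} if it carries a metric $g$, equal to $\delta$ outside a compact set, with $R(g)\geq 0$ and $R(g)\not\equiv 0$. Otherwise it is \emph{rigid}.
\end{defi}

For $\alpha>0$, let $\Sigma_\alpha=\{(r,\theta):r>0,\ |\theta|<\alpha\}$, with the metric $dr^2+r^2d\theta^2$. Here $\theta$ is a real number and is not taken modulo $2\pi$.

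\begin{defi} ---
The \emph{wedge} of angle $2\alpha$ and dimension $n$ is the Riemannian product $W_\alpha=\Sigma_\alpha\times\R^{n-2}$.
\end{defi}

The functions $x_1=r\cos\theta$, $x_2=r\sin\theta$ and the coordinates $x_3=z,x_4,\dots,x_n$ of $\R^{n-2}$ define an isometric immersion $x:W_\alpha\to\R^n$. Tensors are written in these local coordinates, and repeated indices are summed.

\section{Rigid examples}\label{rigid}

Every flat surface is rigid. Indeed, by the Gauss--Bonnet formula, a compactly supported change of metric does not change the total curvature.

A wedge of angle $2\alpha\leq 2\pi$ is rigid in any dimension. It is an open subset of $\R^n$, so a compactly supported deformation extends to a metric on a large torus. A metric with $R\geq0$ on a torus is flat \cite{GL}.

The infinitesimal reason is visible in the following lemma. We write $Lk=\partial_a\partial_bk_{ab}-\Delta\tr k$ for the linearized scalar curvature.

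\begin{lemma}\label{second} ---
Let $h$ and $k$ be compactly supported symmetric tensors on $W_\alpha$, with $\tr h=0$ and $\partial_a\partial_bh_{ab}=0$. Then
$$R(\delta+th+t^2k)=t^2\big(Lk+Q(h)\big)+O(t^3),$$
where the function $Q(h)$ is supported in the support of $h$ and
\begin{equation}\label{Q}
\int Q(h)=\frac14\int\big(2|\dv h|^2-|\nabla h|^2\big).
\end{equation}
\end{lemma}

\pf The expansion is Taylor's formula, as $Lh=0$. For a compactly supported perturbation $g$ of $\delta$, integration by parts gives
$$\int R(g)\,dV_g=\int g^{ab}\big(\Gamma^c_{ad}\Gamma^d_{bc}-\Gamma^c_{ab}\Gamma^d_{cd}\big)\,dV_g.$$
For $g=\delta+th$ we have $\Gamma^d_{cd}=O(t^2)$, because $\tr h=0$. Moreover
$$\Gamma^c_{ad}\Gamma^d_{ac}=\frac{t^2}{4}\big(2\,\partial_dh_{ca}\,\partial_ch_{ad}-|\nabla h|^2\big)+O(t^3).$$
Two more integrations by parts give (\ref{Q}).
\finlem

On $\R^n$, the Fourier transform of such a tensor satisfies $\hat h(\xi,\xi)=0$, hence $2|\hat h\xi|^2\leq|\xi|^2|\hat h|^2$. So (\ref{Q}) is never positive there. This argument is not available on a domain with several sheets.

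\section{Stress fields on a wedge}\label{stress}

In this paragraph and the next we work on $\Sigma\times\R$, where $\Sigma=\Sigma_\alpha$ and $\alpha>\pi$. The indices $i,j$ take the values $1,2$. We write $\df v$ for the symmetric part of the gradient of a vector field $v$.

\begin{defi} ---
A vector field $v$, or a symmetric tensor $b$, is \emph{monochromatic} if it has the form
$$v_i=V_i\cos z,\qquad v_3=-V_3\sin z,$$
$$b_{ij}=\sigma_{ij}\cos z,\qquad b_{i3}=-Y_i\sin z,\qquad b_{33}=-Z\cos z,$$
where $V=(V_1,V_2)$, $V_3$, $\sigma$, $Y$ and $Z$ are defined on $\Sigma$. We write $v=(V,V_3)$ and $b=(\sigma,Y,Z)$.
\end{defi}

The monochromatic tensors with coefficients in $L^2(\Sigma)$ form a Hilbert space $\mathcal H$, with
$$\langle b,b'\rangle=\frac1\pi\int_{\Sigma\times[0,2\pi]}b\cdot b'=\int_\Sigma\big(\sigma\cdot\sigma'+2\,Y\cdot Y'+ZZ'\big).$$
We say that $v$ is in $H^1$ if its coefficients are in $H^1(\Sigma)$. We have
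\begin{equation}\label{def}
\df v=\Big(\df V,\ \tfrac12(V+\nabla V_3),\ V_3\Big).
\end{equation}
In particular, $v$ vanishes on any open set where $\df v$ vanishes.

The tensor $b$ is divergence free if and only if $Y=\dv\sigma$ and $Z=\dv Y$. We call it a \emph{test stress} if moreover $\sigma$ is smooth with compact support in $\Sigma$. Consider the bounded symmetric bilinear form on $\mathcal H$ given by
$$F(b,b')=\big\langle(\tr b)\,\delta-2b,\ b'\big\rangle.$$

\begin{prop}\label{toh} ---
Assume that $F(b,b)>0$ for some test stress $b$. Then, for every $n\geq3$, the $n$-dimensional wedge $W_\alpha$ carries a tensor $h$ as in Lemma \ref{second} with $\int Q(h)>0$.
\end{prop}

\pf Write $\sigma=\frac{\tau}{2}\,\mathrm{Id}+q$, with $q$ trace free. Then $Y=\frac12\nabla\tau+\dv q$ and $\tr b=(\tau-Z)\cos z$, so that
\begin{equation}\label{F}
F(b,b)=-\int_\Sigma\big(2\tau Z+Z^2+2|q|^2+4|Y|^2\big).
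\end{equation}
Let $\mathsf j$ be the rotation by a right angle in the plane. The matrix $\mathsf jq$ is symmetric and trace free. Given a function $\gamma(z,x_4,\dots,x_n)$, put
$$h_{ij}=-2(\mathsf jq)_{ij}\,\partial_z\gamma,\qquad h_{i3}=h_{3i}=(\mathsf jY)_i\,\gamma,$$
all other components being zero. Then $\tr h=0$ and
$$\partial_a\partial_bh_{ab}=2\dv\big(\mathsf j(Y-\dv q)\big)\,\partial_z\gamma=\dv(\mathsf j\nabla\tau)\,\partial_z\gamma=0.$$

Take first $\gamma=\cos z$. Twice the mean value in $z$ of $2|\dv h|^2-|\nabla h|^2$ is
$$2|2\dv q-Y|^2+2(\dv\mathsf jY)^2-4|\nabla q|^2-4|q|^2-2|\nabla Y|^2-2|Y|^2.$$
Integration by parts on $\Sigma$ gives
$$\int|\nabla q|^2=2\int|\dv q|^2,\qquad\int|\nabla Y|^2=\int\big(Z^2+(\dv\mathsf jY)^2\big).$$
The integral over $\Sigma$ of the preceding expression is therefore
$$-\int\big(8\,Y\cdot\dv q+4|q|^2+2Z^2\big)=-\int\big(8|Y|^2+4\tau Z+4|q|^2+2Z^2\big),$$
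which equals $2F(b,b)$ by (\ref{F}).

Now take $\gamma=\chi(z/\ell,x_4/\ell,\dots,x_n/\ell)\cos z$, where $\chi$ is smooth with compact support and $\int\chi^2=1$. Then $h$ has compact support, and
$$4\int Q(h)=\ell^{\,n-2}F(b,b)+O(\ell^{\,n-3})$$
is positive for large $\ell$.
\finlem

We also need to know which tensors are orthogonal to the test stresses. We use the lemma of J.-L. Lions: on a square, a distribution whose gradient is in $H^{-1}$ belongs to $L^2$ (see \cite{ACM}). The second derivatives of $V$ are linear combinations of first derivatives of $\df V$. So a distributional vector field with $\df V\in L^2$ is in $H^1$, and the closed graph theorem gives Korn's inequality
\begin{equation}\label{korn}
\|V\|_{H^1}\leq C\big(\|\df V\|_{L^2}+\|V\|_{H^{-1}}\big)
\end{equation}
on a unit square.

\begin{lemma}\label{perp} ---
An element of $\mathcal H$ which is orthogonal to all test stresses is of the form $\df v$, with $v$ monochromatic and in $H^1$.
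\end{lemma}

\pf Let $(\sigma,Y,Z)$ be this element. The hypothesis means that $\sigma-2\df Y+\nabla^2Z=0$ in the sense of distributions. Put $V=2Y-\nabla Z$ and $V_3=Z$. By (\ref{def}), $\df v=(\sigma,Y,Z)$.

The sector $\Sigma$ is a finite union of open quadrants, so it is covered, with bounded overlap, by open unit squares contained in it. On each square the right hand side of (\ref{korn}) is bounded by the $L^2$ norms of $\sigma$, $Y$ and $Z$. Summing, we get $V\in H^1(\Sigma)$. Finally $\nabla V_3=2Y-V$ is in $L^2$.
\finlem

\section{The critical angle}\label{critical}

Let $f$ be the minimizer of $\int(|\nabla f|^2+f^2)$ in $e^{-r}+H^1_0(\Sigma_\alpha)$, and let $E(\alpha)>0$ be the minimum. The function $f$ is even in $\theta$ and satisfies
$$\Delta f=f,\qquad f(r,\pm\alpha)=e^{-r}.$$
Taking $e^{-r}$ as a competitor gives $E(\alpha)\leq\alpha$. Rescaling $\theta$ gives $E(\alpha')\leq\max(\alpha'/\alpha,\alpha/\alpha')\,E(\alpha)$, so $E$ is continuous. The following definition thus makes sense.

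\begin{defi} ---
We denote by $\alpha_0$ the smallest solution in $(\pi,\frac{3\pi}2)$ of the equation $\tan\alpha=E(\alpha)$, and we call $2\alpha_0$ the \emph{critical angle}.
\end{defi}

As $\alpha_0$ does not exceed the solution $4.493\dots$ of $\tan\alpha=\alpha$, we have
$$2\pi<2\alpha_0<2.87\,\pi.$$

For the rest of this paragraph let $\alpha=\alpha_0$ and $\nu=\pi/(2\alpha)$, so that $\frac13<\nu<\frac12$. We fix $\lambda$ with $1<\lambda<3\nu$. The notation $O_2(r^\lambda)$ means a function whose derivatives of order $m\leq2$ are $O(r^{\lambda-m})$ as $r\to0$. The next lemma is an elementary case of the corner expansions of V. Kondrat'ev \cite{Ko}.

\begin{lemma}\label{expansion} ---
The function $f$ is smooth up to the sides $\theta=\pm\alpha$ for $r>0$, and it is $O(e^{-r})$ at infinity together with its derivatives. There is a constant $c$ such that
$$f=1-\frac{r\cos\theta}{\cos\alpha}+c\,r^\nu\cos\nu\theta+O_2(r^\lambda).$$
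\end{lemma}

\pf Since $(\Delta-1)e^{-r}=-e^{-r}/r$, the maximum principle gives $0\leq f\leq e^{-r}$. The first assertion follows from elliptic estimates.

The function
$$G=f-e^{-r}-r+\frac{r\cos\theta}{\cos\alpha}$$
is even and vanishes on the sides. Both $G$ and $\Delta G$ are bounded for $r\leq1$. Expand $G=\sum G_\kappa(r)\cos\kappa\theta$, where $\kappa=\nu,3\nu,5\nu,\dots$ The functions $G_\kappa$ and
$$G_\kappa''+r^{-1}G_\kappa'-\kappa^2r^{-2}G_\kappa$$
are bounded on $(0,1]$, uniformly in $\kappa$. Solving this Euler equation gives $G_\nu=c\,r^\nu+O(r^2)$. For $\kappa\geq3\nu$ we have $\lambda<\min(\kappa,2)$, and the maximum principle gives
$$|G_\kappa(r)|\leq C\,r^\kappa+\frac{C\,r^\lambda}{\kappa^2-\lambda^2}.$$
Summing over $\kappa$, we obtain the expansion with a remainder $O(r^\lambda)$. This remainder has Laplacian $f$ and boundary values $e^{-r}-1+r$. Schauder estimates on dyadic annular sectors give the bounds on its derivatives.
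\finlem

We now construct a stress field in equilibrium, with no traction on the two faces. In the language of elasticity it comes from an eigenfield of the Cosserat problem (see \cite{Mk}).

\begin{prop}\label{mode} ---
On $\Sigma_{\alpha_0}\times\R$ there is a monochromatic field $w$ in $H^1$, with $\curl w\not\equiv0$, such that
$$b_0=(\dv w)\,\delta-\df w$$
satisfies $\langle b_0,\df v\rangle=0$ for every monochromatic field $v$ in $H^1$.
\end{prop}

\pf {\it Boundary values.} Write $\partial_n=r^{-1}\partial_\theta$ and $p(r)=\partial_nf(r,\alpha)$. By Lemma \ref{expansion},
$$p=\tan\alpha-c\,\nu\,r^{\nu-1}+O(r^{\lambda-1}),$$
and this expansion can be differentiated once. Green's formula and the definition of $\alpha_0$ give
$$\int_0^\infty e^{-r}p(r)\,dr=\tfrac12E(\alpha)=\tfrac12\tan\alpha.$$
Put
$$P(r)=\int_r^\infty e^{r-s}p(s)\,ds,\qquad N(r)=\tfrac12e^{-r}\tan\alpha+\int_0^re^{s-r}p(s)\,ds,$$
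and let $a=\frac12(P+N)$ and $u_0=\frac12(P-N)$. These functions decay exponentially, as do their derivatives. They satisfy
\begin{equation}\label{ode}
a'=u_0,\qquad u_0'=a-p,\qquad a(0)=\tfrac12\tan\alpha,\qquad u_0(0)=0.
\end{equation}
Consequently
$$u_0=c\,r^\nu-\tfrac12r\tan\alpha+O_2(r^\lambda).$$

{\it Extension to the sector.} Consider the odd function
$$U_1=c\,r^\nu\sin\nu\theta-\frac{r\sin\theta}{2\cos\alpha}.$$
On the side $\theta=\alpha$ we have $U_1=c\,r^\nu-\frac12r\tan\alpha$ and $\partial_nU_1=-\frac12$. Let $\chi(r)$ be a cut-off function equal to $1$ near $r=0$. On that side the functions
$$A=u_0-\chi U_1,\qquad B=-\tfrac12e^{-r}-\chi\,\partial_nU_1$$
satisfy $A=O_2(r^\lambda)$ and $rB=O_2(r^\lambda)$. Let $\eta(\theta)$ be equal to $0$ near $\theta=0$ and to $1$ near $\theta=\alpha$. Define
$$U=\chi U_1+\eta(\theta)\big(A(r)+(\theta-\alpha)\,rB(r)\big)$$
for $\theta\geq0$, and extend $U$ as an odd function of $\theta$. Then $U=U_1+O_2(r^\lambda)$, the function $U$ and its derivatives decay exponentially, and
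$$U=u_0,\qquad\partial_nU=-\tfrac12e^{-r}\qquad\textrm{for }\theta=\alpha.$$

{\it The field.} The function $\psi=f\cos z$ is harmonic. We set
$$w=\nabla(U\cos z)+\nabla\psi\times e_z.$$
In the orthonormal frame $(e_r,e_\theta,e_z)$, this is
$$w=(\partial_rU+\partial_nf)\cos z\;e_r+(\partial_nU-\partial_rf)\cos z\;e_\theta-U\sin z\;e_z.$$
In the first two components, the contributions of $c\,r^\nu\sin\nu\theta$ and $c\,r^\nu\cos\nu\theta$ cancel. The linear terms of $U$ and $f$ contribute a constant horizontal vector times $\cos z$. Hence
\begin{equation}\label{growth}
|\nabla w|=O(r^{\nu-1}+r^{\lambda-2})\qquad\textrm{as }r\to0,
\end{equation}
and $w$ is in $H^1$. We have $\curl w=\nabla\partial_z\psi\not\equiv0$, and
\begin{equation}\label{divb}
\dv\big((\dv w)\,\delta-\df w\big)=\tfrac12\curl\curl w.
\end{equation}
So $b_0$ is divergence free.

{\it The traction.} On the face $\theta=\alpha$, (\ref{ode}) gives
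$$w_r=a\cos z,\qquad w_\theta=\tfrac12e^{-r}\cos z,\qquad w_z=-u_0\sin z,$$
and $\psi=e^{-r}\cos z$. The frame is constant along the face. Thus
\begin{align*}
b_0(e_\theta,e_\theta)&=\partial_rw_r+\partial_zw_z=(a'-u_0)\cos z=0,\\
-2\,b_0(e_\theta,e_r)&=2\,\partial_rw_\theta-(\curl w)_z=-e^{-r}\cos z-\partial_z^2\psi=0,\\
-2\,b_0(e_\theta,e_z)&=2\,\partial_zw_\theta+(\curl w)_r=-e^{-r}\sin z+\partial_r\partial_z\psi=0.
\end{align*}
The reflection $\theta\mapsto-\theta$ changes $w$ into $-w$, so the traction also vanishes on the other face.

Integration by parts now gives $\langle b_0,\df v\rangle=0$ if $v\in H^1$ vanishes for small and for large $r$. A cut-off at infinity is harmless, as $b_0$ and $v$ are in $L^2$. A cut-off at distance $\varepsilon$ from the edge creates an error bounded by
$$\frac C\varepsilon\int_{r<2\varepsilon}|b_0|\,|v|.$$
By (\ref{growth}), $b_0$ is in $L^s$ near the edge for some $s>2$. The coefficients of $v$ are in $L^{s'}$ for every finite $s'\geq2$. Choose $s'$ with $\frac1s+\frac1{s'}<\frac12$. H\"older's inequality then shows that the error tends to zero.
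\finlem

\section{Flexible wedges}\label{main}

\begin{theorem}\label{wedge} ---
Let $n\geq3$ and $\alpha>\alpha_0$, for example $2\alpha=3\pi$. Then the wedge $W_\alpha$ is flexible. More precisely, there are a smooth closed ball $\Omega\subset W_\alpha$ and a smooth family of metrics $g_t$, with $g_0=\delta$, such that for small $t>0$
$$g_t=\delta\ \textrm{ outside }\Omega,\qquad R(g_t)>0\ \textrm{ in the interior of }\Omega.$$
\end{theorem}

\pf[ (linear part)] We show here that $F(b,b)>0$ for some test stress on $\Sigma_\alpha$. The proof will be completed in paragraph \ref{construction}.

Let $\mathcal B\subset\mathcal H$ be the closure of the space of test stresses on $\Sigma_\alpha$. Extend the tensor $b_0$ of Proposition \ref{mode} by zero from $\Sigma_{\alpha_0}$ to $\Sigma_\alpha$. It is orthogonal to $\df v$ for every monochromatic $v$ in $H^1$, so it belongs to $\mathcal B$ by Lemma \ref{perp}. On $\Sigma_{\alpha_0}$ we have $\tr b_0=2\dv w$, hence
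$$(\tr b_0)\,\delta-2b_0=2\df w.$$
Taking $v=w$ in Proposition \ref{mode}, we get $F(b_0,b_0)=0$.

Suppose that $F(b,b)\leq0$ for all test stresses, and therefore on $\mathcal B$. By the Cauchy--Schwarz inequality, $F(b_0,b)=0$ for all $b\in\mathcal B$. Lemma \ref{perp} then provides a monochromatic field $v$ in $H^1(\Sigma_\alpha)$ with
$$(\tr b_0)\,\delta-2b_0=2\df v.$$
By (\ref{def}), $v=w$ for $|\theta|<\alpha_0$ and $v=0$ for $|\theta|>\alpha_0$. Thus $b_0=(\dv v)\,\delta-\df v$ on the whole wedge. Elements of $\mathcal B$ are divergence free in the sense of distributions, so the identity (\ref{divb}), applied to $v$, gives $\curl\curl v=0$. The field $\curl v$ is then harmonic, hence real analytic, on the connected manifold $\Sigma_\alpha\times\R$. It vanishes for $|\theta|>\alpha_0$, so it vanishes everywhere. This contradicts $\curl w\not\equiv0$.
\finthm

{\bf Remarks.} We do not know whether the wedges with $\pi<\alpha\leq\alpha_0$ are rigid. That an integral inequality can hold for single-valued competitors and fail for many-sheeted ones is known in another context from the work of D. Burago and S. Ivanov on area functionals \cite{BI}.

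\section{Construction of the metrics}\label{construction}

As in \cite{BMN}, we add a second order term to make the scalar curvature positive at each point. This requires solving $Lk=\phi$ with compact support.

\begin{lemma}\label{solve} ---
Let $O\subset W_\alpha$ be open and connected, and let $\phi\in C_c^\infty(O)$ be orthogonal to $1,x_1,\dots,x_n$. Then $\phi=Lk$ for a symmetric tensor $k$ with compact support in $O$.
\end{lemma}

\pf On a connected oriented manifold, a compactly supported function of integral zero is the divergence of a compactly supported vector field. So $\phi=\partial_aX_a$. As $\int X_a=-\int x_a\phi=0$, we can in turn write $X_a=\partial_bm_{ab}$, with $m$ compactly supported. Replacing $m$ by its symmetric part, we still have $\phi=\partial_a\partial_bm_{ab}$. The tensor $k=m-\frac{\tr m}{n-1}\,\delta$ satisfies $k-(\tr k)\,\delta=m$, so $Lk=\phi$.
\finlem

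\pf[ of Theorem \ref{wedge} (conclusion)] By the linear part and Proposition \ref{toh}, there is a tensor $h$ as in Lemma \ref{second} with $\int Q(h)>0$. Let
$$\bar x=\frac{\int x\,Q(h)}{\int Q(h)}\in\R^n.$$
The wedge is diffeomorphic to $\R^n$, and the convex hull of $x(W_\alpha)$ is $\R^n$. So there is a smooth closed ball $\Omega\subset W_\alpha$ whose interior $O$ contains the support of $h$, and such that $\bar x$ is interior to the convex hull of $x(O)$.

Let $d$ be the distance to $\partial\Omega$. Choose a smooth function $u$ on $W_\alpha$ which vanishes outside $O$ and equals $e^{-1/d}$ on a collar of $\partial\Omega$ in $O$. For some $d_0>0$ we have
\begin{equation}\label{collar}
\Delta u\geq\frac{u}{2d^4}>0,\qquad|\nabla u|=\frac u{d^2}\qquad\textrm{for }0<d\leq d_0.
\end{equation}

There is a function $\phi_1\geq0$ in $C^\infty_c(O)$, positive where $d\geq d_0$, which has the same integrals against $1,x_1,\dots,x_n$ as $Q(h)$. To find it, take finitely many bump functions in $O$ whose centres of mass contain $\bar x$ in the interior of their convex hull. Their combinations with positive coefficients realize all the moment vectors near that of $Q(h)$. We can thus add to a suitable combination a small non-negative function in $C_c^\infty(O)$ which is positive where $d\geq d_0$.

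Lemma \ref{solve} gives a tensor $k$, compactly supported in $O$, with $Lk+Q(h)=\phi_1$. By (\ref{collar}), we can fix $\varepsilon>0$ so that
$$\phi_2=\phi_1+2(n-1)\,\varepsilon\,\Delta u$$
is positive throughout $O$. We set
\begin{equation}\label{gt}
g_t=e^{-2\varepsilon t^2u}\,(\delta+th+t^2k).
\end{equation}
This metric equals $\delta$ outside $O$. Recall that
\begin{equation}\label{conf}
R(e^{-2\varphi}g)=e^{2\varphi}\big(R(g)+2(n-1)\Delta_g\varphi-(n-1)(n-2)|d\varphi|_g^2\big).
\end{equation}
Choose $d_1\leq d_0$ such that $h$ and $k$ vanish where $d\leq d_1$. For $0<d\leq d_1$ and small $t>0$, (\ref{collar}) and (\ref{conf}) give $R(g_t)>0$. On the compact set where $d\geq d_1$, Lemma \ref{second} and (\ref{conf}) give
$$R(g_t)=t^2\phi_2+O(t^3),$$
which is positive for small $t>0$ as well.
\finthm

It follows that mean convexity cannot be dropped from the rigidity theorem for immersed domains \cite{HW,Ra}, although it is not needed for embedded ones.

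\begin{cor} ---
For $n\geq3$, there are a flat metric $\delta$ on the closed $n$-ball, induced by an immersion into $\R^n$, and a scalar flat metric $\tilde g$, such that $\tilde g=\delta$ on the boundary and the mean curvature of the boundary is everywhere strictly larger for $\tilde g$ than for $\delta$.
\end{cor}

\pf Take a smooth closed ball $\Omega'\subset W_\alpha$ with $\Omega$ in its interior, and fix $g=g_t$. Solve $\frac{4(n-1)}{n-2}\Delta_g\zeta=R(g)\,\zeta$ on $\Omega'$, with $\zeta=1$ on the boundary. As $R(g)\geq0$ and $R(g)\not\equiv0$, the solution is positive, subharmonic and not constant. By Hopf's lemma its outer normal derivative is positive. So $\tilde g=\zeta^{4/(n-2)}g$ has the required properties.
\finlem

\section{Arbitrary metrics and initial data}\label{general}

An \emph{initial data set} is a Riemannian manifold $(M,g)$ with a symmetric tensor $K$. Its energy and momentum densities are
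$$\mu=\tfrac12\big(R(g)+(\tr_gK)^2-|K|_g^2\big),\qquad J=\dv_gK-d\tr_gK.$$
We put $\En(g,K)=\mu-|J|_g$. The dominant energy condition is $\En\geq0$.

Fix a small $t>0$, and write the metric (\ref{gt}) as $e^{-2\varphi}(\delta+\beta)$. Thus $\beta$ has compact support in the interior $O$ of $\Omega$, and $\varphi$ is a positive multiple of $e^{-1/d}$ on a collar of $\partial\Omega$ in $O$. As above, $\Omega'\subset W_\alpha$ is a smooth closed ball with $\Omega$ in its interior.

\begin{lemma}\label{stable} ---
Let $(g,K)$ be smooth initial data on $\Omega'$, close enough to $(\delta,0)$ in $C^2\times C^1$. Then $g'=e^{-2\varphi}(g+\beta)$ equals $g$ outside $O$, and
$$\En(g',K)>\En(g,K)\quad\textrm{in }O.$$
\end{lemma}

\pf Near $\partial\Omega$ we have $\beta=0$, and (\ref{conf}) gives
$$\En(g',K)-\En(g,K)=(n-1)\,e^{2\varphi}\Delta_g\varphi+O(\varphi+|d\varphi|).$$
There $|d\varphi|=O(\varphi/d^2)$, whereas $\Delta_g\varphi\geq\varphi/(4d^4)$ for small $d$. These estimates are uniform for $(g,K)$ near $(\delta,0)$. So the inequality holds on a collar $0<d\leq d_2$ which does not depend on $(g,K)$. On the compact set where $d\geq d_2$, it holds for $(\delta,0)$ by Theorem \ref{wedge}, hence for nearby data by continuity.
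\finlem

\begin{theorem}\label{any} ---
Let $(M,g,K)$ be any initial data set of dimension $n\geq3$. There are an immersion $\iota$ of the closed $n$-ball into $M$, with arbitrarily small image, and a metric $g'$ on the ball, equal to $\iota^*g$ near the boundary, such that
$$\En(g',\iota^*K)\geq\En(\iota^*g,\iota^*K),$$
with strict inequality somewhere. In particular, the scalar curvature of any Riemannian metric can be increased on an immersed ball, without changing the metric near the boundary.
\end{theorem}

\pf Choose coordinates around a point of $M$ with $g_{ab}(0)=\delta_{ab}$. For small $s>0$, let $\iota=s\,x:\Omega'\to M$. As $s\to0$, the data $(s^{-2}\iota^*g,\,s^{-1}\iota^*K)$ converge smoothly to $(\delta,0)$. We apply Lemma \ref{stable} and scale back, using $\En(s^{-2}g,s^{-1}K)=s^2\,\En(g,K)$. The last assertion is the case $K=0$.
\finthm

No hypothesis of non-staticity is made. The theorem applies for instance to every open subset of hyperbolic space, of the round sphere or of a Ricci flat manifold.

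\section{Non-existence of an unrestricted quasi-local mass}\label{mass}

The flat ball of Theorem \ref{wedge} cannot be isometrically embedded in $\R^n$. In Minkowski space, however, its sheets can be separated in time.

\begin{theorem}\label{mink} ---
For $n\geq3$, there is a compact embedded spacelike $n$-ball in Minkowski space $\R^{1,n}$, with induced data $(g,K)$, which carries a metric $g'$ such that:
\begin{itemize}
\item[i)] $g'=g$ near the boundary;
\item[ii)] $(g',K)$ satisfies the dominant energy condition;
\item[iii)] $\mu>|J|$ for $(g',K)$ on a non-empty open set.
\end{itemize}
\end{theorem}

\pf For $s>0$, consider the map
$$(s\,\theta,\,x):\Omega'\longrightarrow\R\times\R^n=\R^{1,n}.$$
It is an embedding, since $x$ is an immersion and a point of the wedge is determined by $\theta$ and $x$. The ball $\Omega'$ is compact, so for small $s$ the image is spacelike, and the induced data $(g,K)$ converge smoothly to $(\delta,0)$ as $s\to0$. By the Gauss and Codazzi equations they satisfy $\mu=0$ and $J=0$. Lemma \ref{stable} gives $g'$.
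\finthm

By a \emph{quasi-local mass} we mean here any real function of initial data on the closed $n$-ball, defined at least when the dominant energy condition holds, which depends only on the germ of the data along the boundary sphere. This includes every quantity built from the induced metric, the second fundamental forms and the normal connection of the sphere.

\begin{cor} ---
For $n\geq3$, no quasi-local mass has both of the following properties:
\begin{itemize}
\item[a)] it vanishes for every compact spacelike ball embedded in Minkowski space;
\item[b)] it is positive for all data which satisfy the dominant energy condition and whose energy density is not identically zero.
\end{itemize}
\end{cor}

\pf The data $(g,K)$ and $(g',K)$ of Theorem \ref{mink} agree near the boundary, so they have the same mass. It would be zero by a) and positive by b).
\finlem

Some restriction on the bounding surface is therefore unavoidable for any mass with these two properties, whatever its definition. The corollary does not affect the convex surfaces to which the theorems of \cite{DM,ST,LY,WY} apply.

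\end{document}
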